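# The Riemann hypothesis for finite quantum dilogarithm sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garoufalidis, Radchenko and Wheeler expressed the traces of the quantum modular cocycles $\Omega_{A,B}$ as one-variable sums of finite quantum dilogarithms, and conjectured a Riemann hypothesis for the eigenvalues. We prove this conjecture. We also prove a trace formula, integrality, and integrality of weights for all such sums in any number of variables. As an application we obtain the power-sum formula they predicted for the near-group Turaev–Viro invariants of every closed oriented 3-manifold.

## 1. Introduction

Write $\mathbf e(z)=e^{2\pi iz}$. Fix $\gamma\in\mathrm{SL}_2(\mathbb Z)$ with trace $>2$, conjugated so that its lower-left entry is positive. Define $\varepsilon>1$ and $\tau$ by $\gamma\binom\tau1=\varepsilon\binom\tau1$. Put
$$q=\mathbf e(\tau),\quad L=\mathbb Z+\mathbb Z\tau,\quad G_n=(\varepsilon^n-1)^{-1}L/L,\quad N_n=|G_n|=(\varepsilon^{n/2}-\varepsilon^{-n/2})^2,$$
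and $G_\infty=\bigcup_n G_n=\mathbb QL/L$. Throughout, $\sigma$ is any automorphism of $\overline{\mathbb Q}$ with $\sigma\varepsilon=\varepsilon^{-1}$, extended to an automorphism of $\mathbb C$.

We identify $G_n$ with the group $\mathbb Z^2/\mathbb Z^2(\gamma^n-I)$ of [RW1] by $(u_1,u_2)\mapsto(u_1\tau+u_2)/(\varepsilon^{-n}-1)$. It carries a Gaussian $\langle u\rangle_n$ with values in roots of unity, the nondegenerate bicharacter $\langle u;v\rangle_n=\langle u+v\rangle_n/\langle u\rangle_n\langle v\rangle_n$, and the finite quantum dilogarithm $F_n=F^+_{\gamma^n}$, whose definition is recalled in §4.2. We use two results of Radchenko and Wheeler.

* **(R)** $F_n(0)=\varepsilon^{n/2}$, and $F_n(u)F_n(-u)\langle u\rangle_n=1$ for $u\ne0$ [RW1, Theorem 2].
* **(S)** The $F_n(u)$ are algebraic units, and $|\sigma F_n(u)|=1$ for $u\neq0$. This comes from their proof of Stark's conjecture [RW2]; we quote it as stated in [GRW, §1.2].

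### Previous results

For $B>0$ and $A\ne0,B$, the main theorem of Garoufalidis–Radchenko–Wheeler [GRW, Theorem 1.2] says that the eigenvalues $\lambda$ of the state-integral matrix $\Omega_{A,B,\gamma}(\tau)$ satisfy
$$\sum_\lambda\lambda^n=N_n^{-1/2}\sum_{k\in G_n}\langle k\rangle_n^AF_n(k)^B .\tag{1}$$
They deduce that the $\lambda$ are units in the strip $\varepsilon^{-1/2}\le|\sigma\lambda|\le\varepsilon^{1/2}$, and conjecture that $|\sigma\lambda|=1$. For general cocycles they conjecture integrality and $|\sigma\lambda|\in\varepsilon^{\mathbb Z/2}$ [GRW, Conjecture 1.1].

Let $Z_\gamma$ be the Turaev–Viro invariant of the near-group category $\mathcal C_\gamma$ of [RW1], and let $Z^{\rm red}_\gamma=Z_\gamma/Z_\gamma(S^3)$. They predict that $Z^{\rm red}_{\gamma^n}(Y)$ is a signed sum of $n$-th powers of units [GRW, Conjecture 1.6]. They prove this for $S^1\times\Sigma_g$ and for the figure-eight knot complement. I know of no stronger results on these questions.

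### New results

**Theorem A.** Let $A\in\mathbb Z$, let $m_1,\dots,m_s$ be nonzero integers, and let $w,a_1,\dots,a_s\in G_1$. Put
$$P=\sum_{m_j>0}m_j^2,\qquad Q=\sum_{m_j<0}m_j^2,\qquad r=\max(A,P)+\max(A,Q)-A .$$
Assume that $r\geq1$, and that no $u\in G_\infty$ satisfies $m_iu+a_i=m_ju+a_j=0$ with $m_i>0>m_j$. Then there are algebraic units $\lambda_1,\dots,\lambda_r$ such that
$$N_n^{-1/2}\sum_{k\in G_n}\langle k\rangle_n^A\langle k;w\rangle_n\prod_jF_n(m_jk+a_j)=\lambda_1^n+\dots+\lambda_r^n\qquad(n\ge1).$$
They satisfy $|\sigma\lambda_i|\in\{1,\varepsilon^{-1/2},\varepsilon^{-1},\dots\}$. If $A\ne P,Q$, then $|\sigma\lambda_i|=1$ for all $i$.

Take $s=B$, $m_j=1$ and $w=a_j=0$, and compare with (1).

**Corollary (Riemann hypothesis).** For $B>0$ and $A\neq0,B$, every eigenvalue $\lambda$ of $\Omega_{A,B,\gamma}(\tau)$ satisfies $|\sigma\lambda|=1$.

Theorem A also gives $|\sum_k\sigma F_1(k)^B|\le B\sqrt{N_1}$ for $B\geq1$. By the Erdős–Turán inequality, the numbers $\sigma F_1(k)$, $k\ne0$, therefore equidistribute on the unit circle with discrepancy $O(N_1^{-1/4})$, uniformly in $\gamma$.

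By a *state sum* we mean a sequence
$$S_n=N_n^{-d/2}\sum_{k\in G_n^d}f_n(k),\qquad f_n(k)=\prod_j\langle l_j(k)\rangle_n^{A_j}F_n(l_j(k))^{B_j},$$
where $A_j,B_j\in\mathbb Z$ and the $l_j$ are finitely many integral affine forms with constant terms in $G_1$.

**Theorem B.** For every state sum there are finite multisets $\Lambda_\pm$ of algebraic units such that
$$S_n=\sum_{\lambda\in\Lambda_+}\lambda^n-\sum_{\lambda\in\Lambda_-}\lambda^n\quad(n\geq1),\qquad|\sigma\lambda|\in\varepsilon^{\mathbb Z/2}.\tag{2}$$
In particular $S_n$ is an algebraic integer.

**Theorem C.** For every closed connected oriented 3-manifold $Y$, the sequence $Z^{\rm red}_{\gamma^n}(Y)$, $n\geq1$, has the form (2).

We do not construct the $\mathrm{SL}_2(\mathbb Z)$-cocycle that [GRW] conjecturally attach to $Y$, and we do not show that $|\Lambda_\pm|$ is independent of $\gamma$.

### Method

We treat $\mathbb C/L$ as a curve with Frobenius $z\mapsto z/\varepsilon$, and $q$-difference modules as sheaves on it. The trace formula uses nuclear operators, following the ideas of Dwork, Monsky [Mo] and Ruelle [Ru]; it does not need (S). The theory of weights adapts Deligne's arguments [De, §1], together with the Fourier transform and $L^2$ methods of Laumon [La] and Kiehl–Weissauer [KW].

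## 2. Holonomic modules

Let $R_d=\mathbb C[x_1^{\pm1},\dots,x_d^{\pm1}]$, where $x_i=\mathbf e(z_i)$. Let $\mathcal D_d$ be generated over $R_d$ by commuting invertible $T_i$ with $T_ix_j=q^{\delta_{ij}}x_jT_i$. Note that $q$ is not a root of unity.

Call a $\mathcal D_d$-module *small* if it has an exhaustive increasing filtration $\Gamma_n$ with $x_i^{\pm1}\Gamma_n,\,T_i^{\pm1}\Gamma_n\subset\Gamma_{n+1}$ and $\dim\Gamma_n=O(n^d)$. Subquotients of small modules are small. Call a module *holonomic* if it is a finite iterated extension of small modules.

For a $\mathcal D_{d+e}$-module $M$, let $\mathcal H^i(M)$ be the cohomology of the Koszul complex of $T_1-1,\dots,T_d-1$. It is a $\mathcal D_e$-module. When $e=0$ we write $H^i(M)$. The next lemma is standard in the theory of Bernstein and Sabbah [Sa]; we include a proof for our value of $q$.

**Lemma 1.** Let $M$ be holonomic.

(a) $M$ has finite length.

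(b) $\mathcal H^i(M)$ is holonomic. In particular $H^i(M)$ is finite-dimensional.

(c) Let $e=1$. After a change of variables in $\mathrm{GL}_{d+1}(\mathbb Z)$, the module $\mathcal H^i(M)$ is $\mathbb C[T_{d+1}^{\pm1}]$-torsion for all $i\ne d$.

*Proof.* (a) Let $M\neq0$ be small over $\mathcal D_d$. Choose $v\in M$ whose annihilator in $R_d$ is prime, with zero set $Z$ of dimension $k$. The stabilizer of $Z$ in $q^{\mathbb Z^d}$ has rank at most $k$, since its Zariski closure acts freely on $Z$. Choose $d-k$ indices $I$ such that $q^{\mathbb Z^I}$ meets this stabilizer trivially, and $k$ indices $J$ whose coordinates are algebraically independent on $Z$.

The vectors $T^bx^av$ with $b\in\mathbb Z^I$, $a\in\mathbb Z^J$ are linearly independent, because different $b$ give different irreducible supports of equal dimension. Hence $\liminf n^{-d}\dim\Gamma_n\ge1/d!$. This holds for every nonzero subquotient, which bounds the length.

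(b) It suffices to treat the kernel and cokernel of $T_1-1$ on a simple $M$. If $T_1-1$ is injective, the quotient filtration has $\dim\bar\Gamma_n\le\dim\Gamma_n-\dim\Gamma_{n-1}$, so $n\dim\bar\Gamma_n\le\dim\Gamma_{2n}$. Otherwise $M=\bigoplus_jx_1^j\ker(T_1-1)$. Then the cokernel is isomorphic to the kernel, and $n\dim(\Gamma_n\cap\ker)\le\dim\Gamma_{2n}$.

(c) Let $C=\mathbb C[T_1^{\pm1},\dots,T_{d+1}^{\pm1}]$. The growth bound shows that $M$ has finite $C$-rank. Take a maximal $C$-independent set $v_1,\dots,v_r$. Choose $0\ne g\in C$ that multiplies all $x_i^{\pm1}v_k$, and a finite set of generators of $M$, into $\bigoplus Cv_k$. After inverting all $g(q^\nu T)$, $\nu\in\mathbb Z^{d+1}$, the module $M$ becomes free with basis $v_k$.

Change variables so that the monomials of $g$ have distinct degrees in $T_{d+1}$. The map $C\to\mathbb C(T_{d+1})$ sending $T_1,\dots,T_d$ to $1$ then factors through the localization. So $\mathbb C(T_{d+1})\otimes\mathcal H^{d-j}(M)=\mathrm{Tor}^C_j(M,\mathbb C(T_{d+1}))=0$ for $j>0$. ∎

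## 3. The trace formula

### 3.1. Frobenius modules

For a compact box $U\subset\mathbb R^d$, let $\mathcal O(U)$ be the ring of functions that are holomorphic and $O(e^{C|\operatorname{Im}z|})$, for some $C$, on the tube over some neighbourhood of $U$. For a $\mathcal D_d$-module $M$ put $M(U)=\mathcal O(U)\otimes_{R_d}M$. Let $\ell=m\tau+k\in L^d$ act on $M$ by $T^m$ and on functions by $f(z)\mapsto f(z+\ell)$. This defines $\theta_\ell:M(U+\ell)\to M(U)$.

An *F-module on $\mathbb C^d$* is a $\mathcal D_d$-module $M$ with bijections $\varphi:M(U)\to M(\varepsilon U)$ that are compatible with restriction, are semilinear over $f(z)\mapsto f(z/\varepsilon)$, and satisfy $\varphi\theta_\ell=\theta_{\varepsilon\ell}\varphi$. Thus each map $g(z)=\varepsilon^{-n}z+\ell$, said to have *degree* $n$, gives
$$g^*=\varphi^n\theta_\ell:M(gU)\to M(U).$$
*Base change* means replacing $\gamma,\varepsilon,\varphi$ by a common positive power.

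A representative of $u\in G_n^d$ is fixed by a unique $g$ of degree $n$. Then $g^*$ induces an automorphism $\mathrm{Fr}_{u,n}$ of the fibre $M|_u=M/(x-\mathbf e(u))M$. Its conjugacy class depends only on $u$ modulo $L^d$, and $\mathrm{Fr}_{u,mn}=\mathrm{Fr}_{u,n}^m$. For finite-dimensional fibres, define the *trace function* $t_n^M(u)=\operatorname{tr}\mathrm{Fr}_{u,n}$.

Tensor products over $R_d$ of F-modules are F-modules. So are pullbacks by integral affine maps with constant terms in $(\varepsilon-1)^{-1}L$, because such maps intertwine the maps $g$. Trace functions multiply and pull back accordingly.

Call $M$ *admissible* if it is an increasing union of free $R_d$-modules $M_j$ of one finite rank, such that:

1. for each $u$, the map $M_j|_u\to M|_u$ is bijective for large $j$;
2. for each $g$ of positive degree and each $U$, we have $g^*M_{j+1}(gU)\subset M_j(U)$ for large $j$.

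Admissible modules are flat. Admissibility is preserved by base change, by tensor products, and by pullback along affine forms $\mathbb C^d\to\mathbb C$.

### 3.2. Frobenius on cohomology

**Lemma 2.** Let $M$ be a flat F-module on $\mathbb C^{d+e}$, with $e\le1$. Then $\mathcal H^i(M)$ is an F-module on $\mathbb C^e$, compatibly with base change.

If $e=1$ and $u\in G_n$, let $M_{[u]}$ be the restriction of $M$ to $z_{d+1}=u$. There is a Frobenius-equivariant map $\mathcal H^i(M)|_u\to H^i(M_{[u]})$. It is bijective if $x_{d+1}-\mathbf e(u)$ is injective on $\mathcal H^{i+1}(M)$.

*Proof.* Let $U'$ be a box in auxiliary variables $w$, and put $\nabla f=f(z+1,w)-f(z,w)$. We claim that
$$0\to\mathbb C[x^{\pm1}]\otimes\mathcal O(U')\to\mathcal O([-s,s+1]\times U')\xrightarrow{\nabla}\mathcal O([-s,s]\times U')\to0\tag{3}$$
is exact. A periodic function of exponential growth has a finite Fourier series, which identifies the kernel.

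For surjectivity put $\chi(z)=(i\sqrt\pi)^{-1}\int_{-i\infty}^ze^{\zeta^2}d\zeta$. Given $h$, both $x^k\chi h$ and $x^{-k}(1-\chi)h$ decay exponentially in $|\operatorname{Im}z|$ for large $k$. Since $\nabla$ commutes with $x$, we may assume that $h$ itself decays. Then
$$f(z,w)=\int_{\operatorname{Re}\zeta=c}\frac{h(\zeta,w)\,d\zeta}{1-\mathbf e(z-\zeta)},\qquad \operatorname{Re}z-1<c<\operatorname{Re}z,$$
is independent of $c$ and has the required growth. The residue theorem gives $\nabla f=h$.

Now put $U_s=[-s,s]^d$ and let $U'\subset\mathbb R^e$. We work in the abelian category of pro-vector spaces. The group $L^d$ acts on the pro-object $\mathbf M(U')=(M(U_s\times U'))_{s\to\infty}$. Apply (3) in each of the first $d$ variables and tensor with the flat module $M$. This shows that the cohomology of $\mathbb Z^d$ on $\mathbf M(U')$ is $\mathcal O(U')\otimes_{R_e}M$, in degree zero. Since $e\le1$, the torsion-free $R_e$-module $\mathcal O(U')$ is flat. Hence
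$$H^i(L^d,\mathbf M(U'))=\mathcal O(U')\otimes_{R_e}\mathcal H^i(M).\tag{4}$$
By functoriality of group cohomology, $\varphi$ acts on the left side. This is the F-module structure.

Restriction of functions to $z_{d+1}=u$ gives the equivariant map. The last assertion follows from the long exact sequence for multiplication by $x_{d+1}-\mathbf e(u)$ on $M$. ∎

**Theorem 3.** If $M$ is an admissible holonomic F-module on $\mathbb C^d$, then
$$\sum_{u\in G_n^d}t_n^M(u)=(1-\varepsilon^{-n})^d\sum_i(-1)^{d-i}\operatorname{tr}(\varphi^n\mid H^i(M)).$$

*Proof.* By base change assume $n=1$.

*Step 1: the cochain map.* Take the Koszul resolution of $\mathbb Z$ over $\mathbb Z[L^d]$. Choose a chain endomorphism $\kappa$ that lifts the identity and is semilinear for $\ell\mapsto\ell/\varepsilon$. By (4), $H^*(M)$ is computed by a complex of finite powers of $\mathbf M$, on which Frobenius acts by $\psi(c)=\varphi\circ c\circ\kappa$. The matrix entries of $\psi$ are integer combinations of finitely many operators $g^*$ of degree one.

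Let $\rho=\sum_i(-1)^i\operatorname{tr}\kappa_i\in\mathbb Z[L^d]$. For a character $\chi$ of $L^d/(\varepsilon-1)L^d$, the number $\chi(\rho)$ is the Lefschetz number on $H^*(L^d,\mathbb C_\chi)$. It is $0$ for $\chi\ne1$, and it is $\det(1-\varepsilon^{-1}\mid L^d)=(-N_1)^d$ for $\chi=1$. Hence the image of $\rho$ in $\mathbb Z[L^d/(\varepsilon-1)L^d]$ is $(-1)^d$ times the sum of all group elements. These elements correspond to $G_1^d$, by taking the fixed point of $z\mapsto z/\varepsilon+\ell$.

*Step 2: a Hilbert space.* Take $s$ so large that $gU_{s+3}\subset U_s$ for the finitely many $g$ that occur. Take $j$ such that, from $j$ onwards, admissibility conditions 1 and 2 hold for these $g$, their fixed points, and $U_{s+3}$. In a basis of $M_j$ we have $g^*f=\Phi_g\cdot(f\circ g)$, where $|\Phi_g|\le ce^{c|\operatorname{Im}z|}$ over $U_{s+3}$.

Let $\mathscr H(s',C')$ be the Hilbert space of holomorphic vector functions on the open tube over $U_{s'}$ with $e^{-C'|\operatorname{Im}z|}f\in L^2$. The inclusion $\mathscr H(s'+1,C'-1)\subset\mathscr H(s',C')$ is Hilbert–Schmidt. Indeed, by the mean value inequality, an orthonormal basis of the first space satisfies $\sum|e_i(z)|^2=O(e^{2(C'-1)|\operatorname{Im}z|})$ over $U_{s'}$.

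Fix $C>c+C/\varepsilon+2$ and put $\mathscr H=\mathscr H(s+1,C)\subset M_j(U_s)$. Each $g^*$ maps $\mathscr H$ boundedly into $\mathscr H(s+3,C-2)$. It is therefore of trace class on $\mathscr H$.

Let $u$ be the fixed point of $g$, and let $\alpha_i$ be the eigenvalues of $\mathrm{Fr}_{u,1}$. The space $\mathscr H$ contains all polynomials, so it surjects onto the jets of order $<k$ at $u$. On these jets $g^*$ has eigenvalues $\alpha_i\varepsilon^{-|\nu|}$, with $\nu\in\mathbb Z_{\geq0}^d$ and $|\nu|<k$. An eigenvector vanishing to order at least $k$ has eigenvalue $O(\varepsilon^{-k})$, as its leading Taylor term shows. Letting $k\to\infty$ and using Lidskii's theorem gives
$$\operatorname{tr}(g^*\mid\mathscr H)=(1-\varepsilon^{-1})^{-d}\,t^M_1(u).$$
By Step 1, the alternating trace of $\psi$ on the powers of $\mathscr H$ equals $(-1)^d(1-\varepsilon^{-1})^{-d}\sum_ut_1^M(u)$.

*Step 3: comparison with cohomology.* Any element of $M(U_s)$ is carried into $\mathscr H$ by every sufficiently long word in the $g^*$. First the filtration index drops to $j$, and then the growth exponent evolves by $C'\mapsto c+C'/\varepsilon$. So $\psi$ is locally nilpotent on each $M(U_s)^b/\mathscr H^b$.

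For $\lambda\neq0$, let $E_\lambda$ be the finite-dimensional generalized $\lambda$-eigenspace of $\psi$ in $\mathscr H^b$. By Riesz theory and local nilpotence, $\psi-\lambda$ is bijective on $M(U_s)^b/E_\lambda$. The space $E_\lambda$ does not depend on the large number $s$, because restriction is injective and powers of $\psi$ extend sections to arbitrarily large boxes.

Thus the $E_\lambda$ form a subcomplex on which $\psi-\lambda$ is nilpotent, and $\psi-\lambda$ is invertible on the quotient complex. The cohomology of this subcomplex is therefore the generalized $\lambda$-eigenspace of $H^*(M)$. Sum $\lambda$ times its Euler characteristic over all $\lambda\ne0$ and apply Lidskii's theorem again. The alternating trace of Step 2 equals $\sum_i(-1)^i\operatorname{tr}(\varphi\mid H^i(M))$. ∎

## 4. Modules in one variable

### 4.1. Lattices and minimal modules

Write $R=R_1$, $\mathcal D=\mathcal D_1$ and $K=\mathbb C(x)$. Let $\mathcal M$ be the ring of meromorphic functions on $\mathbb C$ that have, in every vertical strip, finitely many poles and at most exponential growth at infinity. Its $1$-periodic elements form $K$.

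A *difference module* is a finite-dimensional $K$-space $V$ with a bijective semilinear operator $T$. An *F-space* is a difference module with a semilinear bijection $\varphi$ of $\mathcal M\otimes_KV$ satisfying $\varphi\theta_\ell=\theta_{\varepsilon\ell}\varphi$. We call $V$ *irreducible* if it has no proper nonzero $T$-stable subspace, and *F-simple* if it has no proper nonzero F-subspace. We call $V$ a *character* if it has rank one and a basis vector $v$ with $Tv\in\mathbb Cv$.

Fix a basis of $V$, and let $\Lambda^0_z$ be its span over the ring $\mathcal O_z$ of holomorphic germs at $z$. Define
$$\Lambda_z^\pm=\theta_{m\tau}\Lambda^0_{z+m\tau}\quad(\pm m\gg0),\qquad\Lambda_z=\Lambda_z^++\Lambda_z^- .$$
The lattices $\Lambda^\pm_z$ do not depend on the basis. They are exact in $V$ and commute with tensor products, duals and the $\theta_\ell$.

They are also preserved by $\varphi$. To see this, put $h(m\tau+k)=m$ for $m,k\in\mathbb Q$. Then $h(y)=(y-\sigma y)/(\tau-\sigma\tau)$, so
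$$h(y/\varepsilon)=\varepsilon h(y)+O(1)\quad\text{for bounded }y.\tag{5}$$
Take bounded $\ell\in L$ with $h(\ell)\to\pm\infty$. Then $h(\varepsilon\ell)\to\pm\infty$, and the matrix of $\varphi$ is eventually holomorphic and invertible at $\varepsilon(z+\ell)$. Hence $\varphi\Lambda^\pm_z=\Lambda^\pm_{\varepsilon z}$.

Call $z$ *singular* if $\Lambda_z^+\ne\Lambda_z^-$, and *regular* otherwise. The singular points form a finite $\varepsilon$-stable subset of $\mathbb C/L$, so they lie in $G_\infty$. Put
$$V_{\min}=\{v\in V: v\in\Lambda_z\text{ for all }z\}.$$

**Lemma 4.** (a) $V_{\min}$ is the smallest $\mathcal D$-submodule spanning $V$. It is simple if and only if $V$ is irreducible.

(b) $V_{\min}$ is an admissible holonomic F-module, with fibres $\Lambda_u/(z-u)\Lambda_u$.

(c) If $M$ is a holonomic F-module on $\mathbb C$, then $V=K\otimes_RM$ is an F-space. For all but finitely many $u\in\mathbb C/L$, the element $x-\mathbf e(u)$ is injective on $M$, and $M|_u=V_{\min}|_u$.

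*Proof.* (a) For all but finitely many values of $\mathbf e(z)$, the lattice $\Lambda^0_z$ equals $\Lambda_z^+$ or $\Lambda_z^-$. After rescaling the basis by a polynomial, we have $\Lambda^0_z\subset\Lambda_z$ everywhere. Partial fractions then show that $V_{\min}$ generates every $\Lambda_z$. A spanning submodule contains a basis, so its local lattices contain $\Lambda^\pm_z$, and it contains $V_{\min}$. The statement about simplicity follows.

(b) By (a), $V_{\min}$ is generated by a basis. Each generator is killed by a nonzero element of the domain $\mathcal D$, so $V_{\min}$ is small.

Let $M_j$ consist of the $v\in V_{\min}$ that lie in $\Lambda^0_z$ at all singular $z$ with $|h(z)|>j$. The quotient of $M_j$ by the $R$-span of the basis has finite length, so $M_j$ is free. Condition 1 is clear.

Taking coordinates in a basis of $M_j$ shows that $M_j(U)$ consists of the meromorphic sections over $U$ that have finitely many poles, have exponential growth, and satisfy the lattice conditions defining $M_j$. The same description holds for $V_{\min}(U)$, so $\varphi$ acts on it.

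For condition 2, let $z\in U$ be singular with $|h(z)|>j$. If $j$ is large, then $|h(gz)|>j+1$ by (5), and the matrix of $g^*$ is holomorphic at $z$. So $g^*M_{j+1}(gU)\subset M_j(U)$.

(c) We have $\mathcal O(U)\otimes_RK=\mathcal O(U)\otimes_{\mathbb C[z]}\mathbb C(z)$. Hence $\varphi$ passes to $V$, with an invertible matrix over $\mathcal M$. The modules $M_{\rm tors}$ and $(M/M_{\rm tors})/V_{\min}$ are $R$-torsion and of finite length over $\mathcal D$. So they are supported on finitely many $q$-orbits. ∎

We write $t^V_n$ and $H^i(V)$ for the trace function and cohomology of $V_{\min}$.

Put $\omega_uV=\Lambda_u^+/(z-u)\Lambda^+_u$. For $u\in G_n$, choose a basis $e_i$ of $\Lambda_u^+$ such that the $(z-u)^{-m_i}e_i$ form a basis of $\Lambda_u^-$. Frobenius preserves both lattices, so its matrix on $\omega_uV$ is block triangular with respect to the $m_i$. Say that the eigenvalues of the block $m_i=m$ have *type* $m$. Types add under tensor products and change sign under duality.

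The lattice $\Lambda_u$ has basis $(z-u)^{-\max(m_i,0)}e_i$. Comparing diagonal entries for all powers of Frobenius shows that
$$\text{the eigenvalues on }V_{\min}|_u\text{ are the }\alpha\,\varepsilon^{n\max(m,0)},\text{ with }\alpha\text{ of type }m.\tag{6}$$

### 4.2. The basic modules

Let $\Phi(z)$ be the value at $\tau$ of the meromorphic continuation of $(\mathbf e(z);\mathbf e(\tau))_\infty/(\mathbf e(z/(c\tau+d));\mathbf e(\gamma\tau))_\infty$, where $(c,d)$ is the bottom row of $\gamma$. Let $\mu$ be the eta multiplier of $\gamma$, a root of unity. By [RW1, §2], $\Phi$ is a finite product of translates of Faddeev's function $\phi$ with periods $1,\varepsilon$, which satisfies $\phi(z-1)=(1-\mathbf e(z/\varepsilon))\phi(z)$.

The zeros and poles of $\phi$ are real. In vertical strips, $\phi$ tends to $1$ at $+i\infty$, and at $-i\infty$ it is asymptotic to $\mathbf e$ of a real quadratic polynomial. So $\phi,\Phi\in\mathcal M^\times$.

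The eta transformation law gives $\mu\Phi(0)=\varepsilon^{1/2}$. For $u=(u_1\tau+u_2)/(\varepsilon^{-1}-1)\notin L$, the definition of $F_1$ is
$$F_1(u)=\mu\Phi(u)/(\mathbf e(u);q)_{u_1}.$$

Let $E=Kv$, with $Tv=(1-x)v$ and $\varphi v=\mu\Phi v$. The difference equations of $\Phi$ [RW1, §2.2] say exactly that $E$ is an F-space. Its only singular point is $0$, where $\Lambda_0^-=\mathcal O_0v$ and $\Lambda^+_0=z\mathcal O_0v$. The eigenvalue on $\omega_0E$ is $\varepsilon^{-1/2}$, of type $1$. We have
$$\mathcal E:=E_{\min}=\bigcup_{j\geq0}R\,(x;q)_{-j}\,v,\qquad t_n^{\mathcal E}=F_n .$$
Indeed, at $u\ne0$ the operator $\varphi\theta_{-u_1\tau-u_2}$ multiplies $v$ by $\mu\Phi(u)(q^{u_1}\mathbf e(u);q)_{-u_1}=F_1(u)$. For general $n$, use the cocycle relation $\Phi_{\gamma^n}(z)=\prod_{0\le j<n}\Phi(z/\varepsilon^j)$. At $z=0$ this relation also gives $\mu_{\gamma^n}=\mu^n$.

In $E\otimes[-1]^*E$, the vector $e=(1-x)v\otimes v$ satisfies $Te=-qxe$. So this F-space has no singular points. Its trace function is $\langle u\rangle_n^{-1}$, by (R) for $u\ne0$ and directly at $u=0$. Let $\mathcal G$ be the minimal module of its dual. It is free of rank one, $T$ multiplies the generator by $-(qx)^{-1}$, and the trace function is $\langle u\rangle_n$.

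Finally, on $\mathbb C^2$ with coordinates $(z,w)$ and $y=\mathbf e(w)$, put $\mathcal P=(z+w)^*\mathcal G\otimes z^*\mathcal G^{-1}\otimes w^*\mathcal G^{-1}$. The two shifts multiply its generator by $y^{-1}$ and $x^{-1}$. Its trace function is $\langle u;w\rangle_n$.

### 4.3. Irreducible constituents

The functor $\omega_u$ is a fibre functor on the rigid tensor category of difference modules. So $V$ has a Tannaka group $H\subset\mathrm{GL}(\omega_uV)$ [DMOS, II.2.11]. Submodules of $V$ correspond to $H$-stable subspaces. For every tensor construction $W$ on $V$ we have
$$H^0(W)=W^{T=1}=(\omega_uW)^H,\tag{7}$$
compatibly with Frobenius when $u\in G_\infty$.

**Lemma 5.** After base change, every F-space has a filtration by F-subspaces with irreducible quotients. An F-simple F-space becomes a direct sum of irreducible F-spaces of the form $\varphi^iV'$, for a single $V'$.

*Proof.* We first show that $\varphi$ permutes the difference submodules. Let $V'\subset V$ have rank $k$, and let $v$ span $\wedge^kV'$. Then $\theta_1\varphi v=\varphi\theta_{1/\varepsilon}v=c(\mathbf e(z/\varepsilon))\varphi v$ for a rational function $c$.

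Factor $c$. A product $b$ of translates of $\phi^{\pm1}$ and a function $\mathbf e(\alpha z^2+\beta z)$ with $\alpha$ real then satisfies $b(z+1)c(\mathbf e(z/\varepsilon))=b(z)$. The vector $b\,\varphi v$ is $1$-periodic with coordinates in $\mathcal M$, so it lies in $\wedge^kV$. It is decomposable and spans a $T$-stable line. It therefore defines a submodule, denoted $\varphi V'$, with the same meromorphic span as $\varphi(V')$.

The submodules of minimal positive rank form a projective variety, namely the $H$-fixed locus in a Grassmannian of $\omega_0V$. Frobenius preserves this variety. Apply Borel's fixed point theorem to the identity component of the Zariski closure of its powers. We get an irreducible $V'$ with $\varphi^mV'=V'$ for some $m\geq1$.

Induction on the rank gives the filtration. If $V$ is F-simple, then $V=\sum_i\varphi^iV'$, and a subfamily gives a direct sum. ∎

## 5. Weights

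An eigenvalue $\alpha$ of $\mathrm{Fr}_{u,n}$ or of $\varphi^n$ has *weight* $\beta$ if $|\sigma\alpha|=\varepsilon^{n\beta/2}$. An F-space is *pure of weight $\beta$* if all eigenvalues have weight $\beta$ at all but finitely many $u\in G_\infty$. It is *real* if, for all but finitely many $u$, all the numbers $\sigma t_n(u)$ are real. Weights do not change under base change. Multiplying $\varphi$ by a constant shifts them by any prescribed amount.

Given finitely many nonzero complex numbers, Dirichlet's approximation theorem gives arbitrarily large $n$ for which all their $n$-th powers have argument in $[-\pi/3,\pi/3]$. We say that such $n$ *align* them.

**Lemma 6.** Every F-space of rank one is pure. A character has trace function $a^n\chi_n(u)$, where $\chi_n$ is a group character of $G_n$ that is trivial either for all $n$ or for none.

*Proof.* Let $V=Kv$ be a character, with $\varphi v=\Psi v$. The meromorphic function $\Psi'/\Psi$ is periodic under the dense group $L$, so $\Psi=ae^{bz}$. For suitable $\kappa$, the section $v'=e^{\kappa z}v$ satisfies $\varphi v'=av'$ and $\theta_\ell v'=\chi(\ell)v'$. Then $\chi(\varepsilon\ell)=\chi(\ell)$, so $\chi$ has finite order, and $t_n(u)=a^n\chi((1-\varepsilon^{-n})u)$. This proves both assertions for characters.

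In general write $Tv=c(x)v$. The type at a point is the degree of the divisor of $c$ along the corresponding $q$-orbit. After base change, tensor with powers of translates of $E$ to make all types zero. These factors are pure by (S). Now $c=c_0x^kb(qx)/b(x)$ with $b\in K^\times$, so $V$ is a character times a power of $\mathcal G$. ∎

**Lemma 7.** Let $V$ be an F-space, $X\subset G_1$ and $\rho>0$. Suppose that all eigenvalues $\nu$ on $H^0(V)$ satisfy $|\sigma\nu|\le\rho$, and that
$$\operatorname{Re}\sum_{u\in G_n\setminus X}\sigma t_n(u)\ge-C(\varepsilon\rho)^n\quad\text{for all }n.$$
Then every eigenvalue $\alpha$ of $\mathrm{Fr}_{u,1}$, $u\in X$, satisfies $|\sigma\alpha|\le\varepsilon\rho$.

*Proof.* Let $\eta$ run over the eigenvalues on $H^1(V)$. Applying $\sigma$ to Theorem 3 gives
$$\sum_\alpha(\sigma\alpha)^n+(\varepsilon^n-1)\sum_\eta(\sigma\eta)^n=(\varepsilon^n-1)\sum_\nu(\sigma\nu)^n-\sum_{u\in G_n\setminus X}\sigma t_n(u).$$
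Take $n$ aligning all $\sigma\alpha$ and $\sigma\eta$, and take real parts. We get $|\sigma\alpha|^n=O((\varepsilon\rho)^n)$ along these $n$. ∎

**Proposition 8.** Let $V$ be pure of weight $\beta$. At every $u\in G_\infty$, an eigenvalue of type $m$ has weight $\beta+m$. So the corresponding eigenvalue on $V_{\min}|_u$ has weight $\beta-|m|$, and all weights at regular points equal $\beta$. If $\beta=0$, then $\overline{\sigma t_n^V(u)}=\sigma t_n^{V^\vee}(u)$ for all $u\in G_n$.

*Proof.* We may assume $\beta=0$. After base change, $u$ and the finitely many exceptional or singular points form a set $X\subset G_1$. Let $\alpha$ have type $m$, and let $E_u$ be the translate of $E$ that is singular at $u$.

For $k\in\mathbb Z$, the F-space $W=(V\otimes E_u^{\otimes(-m)})^{\otimes k}$ has weight $0$ outside $X$. By (7), $H^0(W)$ has weight $0$. The number $(\alpha\varepsilon^{m/2})^k$ is an eigenvalue of type $0$, so by (6) it occurs on $W_{\min}|_u$. Lemma 7 applies with $\rho=1$, since $N_n<\varepsilon^n$. It gives $|\sigma(\alpha\varepsilon^{m/2})|^k\le\varepsilon$ for all $k\in\mathbb Z$. Hence $|\sigma\alpha|=\varepsilon^{m/2}$.

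The remaining assertions follow from (6). In particular, the eigenvalues $\alpha\varepsilon^{n\max(m,0)}$ for $V$ and $\alpha^{-1}\varepsilon^{n\max(-m,0)}$ for $V^\vee$ have complex conjugate images under $\sigma$. ∎

**Proposition 9.** The irreducible constituents of a real F-space, taken after base change, are pure.

*Proof.* By Lemma 5 we may assume $V=\bigoplus V_i$, with $V_i$ irreducible of rank $r_i$. By Lemma 6, $\det V_i$ is pure, say of weight $r_i\beta_i$. Order the summands so that $\beta_1\geq\beta_2\geq\cdots$. Fix a regular $u\in G_\infty$. After base change, $u$ and all exceptional or singular points form a set $X\subset G_1$. Write $\mathrm{Fr}=\mathrm{Fr}_{u,1}$.

The Tannaka group $H$ has a faithful semisimple representation, so it is reductive. It is therefore the pointwise stabilizer of its invariant tensors [DMOS, I.3.1]. By (7), $\mathrm{Fr}$ lies in the normalizer $\mathcal N$ of $H$ in $\prod\mathrm{GL}(\omega_uV_i)$.

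Decompose the Lie algebra of $\mathcal N$ under $H$ as $\mathfrak n=\mathfrak n^H\oplus\mathfrak n'$. By Schur's lemma, $\mathfrak n^H$ consists of block scalars. Since $H$ acts trivially on $\mathfrak n/\mathfrak h$, we have $\mathfrak n'\subset\mathfrak h$. The block traces are $H$-invariant, so they vanish on $\mathfrak n'$.

After a further base change, $\mathrm{Fr}$ lies in the identity component of $\mathcal N$. Thus $\mathrm{Fr}=h\zeta$, where $h\in H$ has all block determinants $1$ and $\zeta=(\zeta_i)$ is block scalar. By Proposition 8 for $\det V_i$, the scalar $\zeta_i$ has weight $\beta_i$.

Fix $i$. Put $a=1+\sum_{j<i}r_j$ and $b=\beta_i+\sum_{j<i}r_j\beta_j$, and let $W=(\wedge^aV)^{\otimes2k}$. Frobenius acts on $H^0(W)$ through $\zeta$, so with weights at most $2kb$. By Newton's identities $\wedge^aV$ is real, so $\sigma t_n^W\geq0$ outside $X$. Lemma 7 shows that the weights of $\wedge^a\mathrm{Fr}$ are at most $b+1/k$ for every $k\geq1$, hence at most $b$.

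If $\alpha$ is an eigenvalue on $\omega_uV_i$, then $\alpha\prod_{j<i}\det(\mathrm{Fr}\mid\omega_uV_j)$ is an eigenvalue of $\wedge^a\mathrm{Fr}$. So $\alpha$ has weight at most $\beta_i$. These weights sum to $r_i\beta_i$, so all of them equal $\beta_i$. ∎

### The Fourier transform

Let $V$ be irreducible and not a character, and put $M=V_{\min}$. By Lemma 2,
$$\widehat M=\mathcal H^1(z^*M\otimes\mathcal P)=M[y^{\pm1}]/(y^{-1}T-1)$$
is an F-module in the variable $w$. As a vector space it is $M$, with $y$ acting as $T$ and the shift acting as $x^{-1}$. So it is simple. It is torsion-free, because $T$ has no eigenvector in $V$.

By Lemma 4, $\widehat M=\widehat V_{\min}$ for an irreducible F-space $\widehat V$. The slices of $z^*M\otimes\mathcal P$ have $H^0=0$, and $\mathcal H^2=0$. So Lemma 2 and Theorem 3 give $\widehat M|_0=H^1(V)$ and
$$t_n^{\widehat V}(w)=(1-\varepsilon^{-n})^{-1}\sum_{u\in G_n}t_n^V(u)\langle u;w\rangle_n\qquad\text{for all }w\in G_n.\tag{8}$$

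**Theorem 10.** If moreover $V$ is pure of weight $0$, then $\widehat V$ is pure of weight $-1$.

*Proof.* By (8) and Proposition 8, $\widehat V\oplus[-1]^*\widehat{V^\vee}$ is real. By Proposition 9, $\widehat V$ is pure of some weight $\beta$. Let $r$ be the rank of $V$. Parseval's identity and Proposition 8 give
$$\sum_{w\in G_n}|\sigma t_n^{\widehat V}(w)|^2=\varepsilon^{-n}\sum_{u\in G_n}|\sigma t_n^V(u)|^2\le r^2.\tag{9}$$

Suppose $\beta\geq0$. Choose more than $4r^2$ regular points of $\widehat V$ in $G_\infty$, and base change so that they lie in $G_1$. Take $n$ aligning the $\sigma$-images of all their eigenvalues. Each point contributes at least $1/4$ to the left side of (9), a contradiction. So $\beta<0$. By Proposition 8 and (8) at $w=0$,
$$\sum_{u\in G_n}\sigma t_n^V(u)=o(\varepsilon^n).\tag{10}$$
This holds for every irreducible non-character that is pure of weight $0$.

We claim that every nonzero $W$ that is pure of weight $b$ satisfies
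$$0<\limsup_n\ \varepsilon^{-(1+b)n}\sum_{u\in G_n}|\sigma t_n^W(u)|^2<\infty.\tag{11}$$
We may assume $b=0$. The upper bound follows from Proposition 8.

For the lower bound we may base change. Up to $O(1)$, the sum equals $\sum_{W'}\sum_u\sigma t_n^{W'}(u)$, where $W'$ runs over the irreducible constituents of $W\otimes W^\vee$. One of these is the trivial F-space. By (10) and Lemma 6, the normalized sum is $\sum_j(\sigma a_j)^n+o(1)$, where the finite sum is nonempty and $|\sigma a_j|=1$. Aligning the $\sigma a_j$ proves (11).

Apply (11) to $V$ and $\widehat V$, and compare with the equality in (9). This forces $1+\beta=0$. ∎

**Corollary 11.** If $V$ is F-simple and pure of weight $\beta$, then all weights on $H^*(V)$ lie in $\beta+\mathbb Z$.

*Proof.* By Lemma 5 we may assume that $V$ is irreducible, and we may take $\beta=0$. By (7), $H^0(V)$ has weight $0$. If $V$ is a character, Lemma 6 and Theorem 3 show that $\operatorname{tr}(\varphi^n|H^1)-\operatorname{tr}(\varphi^n|H^0)$ is $0$ or $a^n(\varepsilon^n-1)$, with $a$ of weight $0$. Otherwise $H^1(V)=\widehat V_{\min}|_0$, and Theorem 10 and Proposition 8 apply. ∎

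## 6. Proofs of Theorems B and A

### Proof of Theorem B

By (R),
$$F_n(u)^{-1}=\langle u\rangle_nF_n(-u)-N_n^{-1/2}\sum_{v\in G_n}\langle u;v\rangle_n .$$
So $S_n$ is an integer combination of state sums with all $B_j\ge0$. We assume this from now on.

*Power sums.* The F-module $M=\bigotimes_jl_j^*(\mathcal G^{\otimes A_j}\otimes\mathcal E^{\otimes B_j})$ is admissible and has trace function $f_n$. It is the union of the modules $D_m^{-1}R_d$, where
$$D_m=\prod_{l_j\text{ nonconstant}}\ \prod_{i=1}^m(1-q^{-i}\mathbf e(l_j))^{B_j}.$$
For a suitable constant $c$, each $T_i^{\pm1}$ sends $D_m^{-1}$ to $D_{m+c}^{-1}$ times a Laurent polynomial of degree bounded independently of $m$. So for large $c'$, the filtration $\Gamma_m=\{p/D_{cm}:\deg p\le c'm\}$ shows that $M$ is small. Theorem 3 gives
$$S_n=\varepsilon^{-nd/2}\sum_i(-1)^{d-i}\operatorname{tr}(\varphi^n\mid H^i(M)).\tag{12}$$
After cancellation, $S_n=\sum c_\lambda\lambda^n$ with distinct $\lambda\in\mathbb C^\times$ and nonzero integers $c_\lambda$.

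*Weights.* Let $\mathcal W$ be the complex span of the sequences $\lambda^n$ with $|\sigma\lambda|\in\varepsilon^{\mathbb Z/2}$. We show that $S_n\in\mathcal W$ by induction on the number of variables, for all $\gamma$ at once. With no variables, $S_n=S_1^n$, and the claim follows from (R) and (S).

Consider a sum in $d+1$ variables. Obtain $f'_n$ from $f_n$ by replacing each $\langle l\rangle_n$ with its inverse and each $F_n(l)$ with $\langle l\rangle_nF_n(-l)$. By (R) and (S), $\sigma f_n'=\overline{\sigma f_n}$. Let $M'$ be the module of $f'_n$. Change variables so that Lemma 1(c) holds for $M\oplus M'$. Put
$$V^i=K\otimes\mathcal H^i(M),\qquad p_n(u)=(1-\varepsilon^{-n})^{-d}\sum_{k\in G_n^d}f_n(k,u),$$
and define $V'^i$ and $p_n'$ in the same way. By Lemmas 2 and 4(c) and Theorem 3, for all but finitely many $u$,
$$p_n(u)=\sum_i(-1)^{d-i}t_n^{V^i}(u).\tag{13}$$

For $i\neq d$, every simple factor of $\mathcal H^i(M\oplus M')$ contains a $T$-eigenvector. So the irreducible constituents of $V^i$ and $V'^i$ are characters, which are pure. After base change, outside a finite set,
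$$p+p'=t^{V^d}+t^{V'^d}+t^{C_+}-t^{C_-},$$
where $C_\pm$ are direct sums of characters. By Lemma 6, dualizing the summands of $C_-$ and rescaling their Frobenius maps gives an F-space $C'_-$ with $\sigma t^{C'_-}=\overline{\sigma t^{C_-}}$. Since $\sigma(p+p')$ is real, the F-space $V^d\oplus V'^d\oplus C_+\oplus C_-'$ is real. By Proposition 9, the irreducible constituents of $V^d$ are also pure.

Return to the original $\gamma$. Every F-simple subquotient $W$ of any $V^i$ is pure, because its summands in Lemma 5 are pure and $\varphi$ identifies their local Frobenius maps. Thus (13) reads $p_n(u)=\sum_W\pm t_n^W(u)$ outside a finite set, with each $W$ pure and F-simple.

Fix $u$, and let $m$ be minimal with $u\in G_m$. Extend the sequences $p_n(u)$ and $t_n^W(u)$ by zero when $m\nmid n$. The extension by zero of $\alpha^{n/m}$ is $m^{-1}\sum_{\nu^m=\alpha}\nu^n$. Hence $p_n(u)\in\mathcal W$, by the induction hypothesis for $\gamma^m$. Likewise $t^W_n(u)\in\mathcal W$ for every $u$ when $W$ has integer weight, by Proposition 8.

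Distinct exponential sequences are linearly independent. So at all but finitely many $u$, the terms with $W$ of non-integer weight cancel, and we omit them. Now sum over $u$. The remaining $W$ contribute elements of $\mathcal W$, by Theorem 3 and Corollary 11. The finitely many exceptional points contribute elements of $\mathcal W$, by the previous paragraph. Therefore
$$(1-\varepsilon^{-n})\,\varepsilon^{n(d+1)/2}S_n=\sum_{u\in G_n}p_n(u)\in\mathcal W .$$
Multiplication by this prefactor is injective and preserves weights modulo $\mathbb Z$. Since $S_n$ is a sum of exponentials by (12), it follows that $S_n\in\mathcal W$.

*Units.* The $S_n$ are algebraic. So $\mathrm{Aut}(\mathbb C/\overline{\mathbb Q})$ permutes the finitely many $\lambda$, and they are algebraic.

By (S), $(\varepsilon^{n/2}-\varepsilon^{-n/2})^dS_n$ is an algebraic integer for all $n$, where $d$ is again the number of variables. Its generating function therefore has no pole in any $p$-adic open unit disc. So the bases of the exponentials occurring in it are algebraic integers (compare [GRW, §3.2]). Each coset $\lambda\varepsilon^{\mathbb Z/2}$ contains such a base, so $\lambda$ is integral. Finally $\sigma\lambda\cdot\overline{\sigma\lambda}\in\varepsilon^{\mathbb Z}$ is a unit, so $\lambda$ is a unit. ∎

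### Proof of Theorem A

Let $M=\mathcal G^{\otimes A}\otimes\mathcal P_{[w]}\otimes\bigotimes_j(m_jz+a_j)^*\mathcal E$ and $V=K\otimes M$. By (S), $V$ is pure of weight $0$.

The local lattice of the $j$-th dilogarithm factor is its $\Lambda^-$ if $m_j>0$, and its $\Lambda^+$ if $m_j<0$. In either case it contains the other one. By hypothesis, factors of opposite signs have no common singular point. Hence $M=V_{\min}$, and $M$ is simple.

The natural basis vector $v\in M$ satisfies $Tv=c(x)v$, where
$$c(x)=\mathrm{const}\cdot x^{-A}\prod_j(\mathbf e(a_j)x^{m_j};q)_{m_j}.$$
In $\mathbb C^\times$, the function $c$ has $P$ zeros and $Q$ poles, and no zero shares a $q$-orbit with a pole. It behaves like $x^{Q-A}$ at $0$ and like $x^{P-A}$ at $\infty$. So $c=p/b$ with coprime polynomials and $\max(\deg p,\deg b)=r$.

The module $\widetilde M=\mathcal D/\mathcal D(bT-p)$ surjects onto $M$. Over $R$ it has generators $T^k$ and relations $b(q^kx)T^{k+1}=p(q^kx)T^k$. At each point of $\mathbb C^\times$, either all $b(q^kx)$ or all $p(q^kx)$ are units. So locally $\widetilde M$ is an increasing union of free modules of rank one. It is thus torsion-free of rank one, and $\widetilde M=M$.

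Write $bT-p=\sum_{i=0}^rx^i(b_iT-p_i)$. The coefficients for $i=0$ and $i=r$ are nonzero, so $M$ has rank $r$ over $\mathbb C[T^{\pm1}]$. Thus $V$ is not a character, and $\widehat V$ has rank $r$.

By (8), the sum in Theorem A equals $\varepsilon^{-n/2}t_n^{\widehat V}(0)$. So the $\lambda_i$ are $\varepsilon^{-1/2}$ times the $r$ eigenvalues on $\widehat V_{\min}|_0$. They are units by Theorem B. The number $\varepsilon^{-1/2}$ has weight $1$, so by Theorem 10 and Proposition 8 the $\lambda_i$ have weights in $\{0,-1,-2,\dots\}$.

If $A\neq P,Q$, the coefficients for $i=0$ and $i=r$ are units of $\mathbb C[T^{\pm1}]$. Then $\widehat M$ is free of rank $r$ over $\mathbb C[y^{\pm1}]$, so $\widehat V$ has no singular points. By Proposition 8, all $\lambda_i$ have weight $0$. ∎

## 7. Proof of Theorem C

The simple objects of $\mathcal C_{\gamma^n}$ are the elements of $G_n$, of dimension $1$, and an object $\rho$ of dimension $\Delta=\varepsilon^{-n}-1=-\varepsilon^{-n/2}\sqrt{N_n}$.

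Choose a one-vertex branched triangulation of $Y$ [BP], with $t$ tetrahedra and hence $t+1$ edges. By [BW, TV], $Z^{\rm red}_{\gamma^n}(Y)$ is a sum over labellings of the edges by simple objects and of the faces by basis vectors of multiplicity spaces. An edge contributes the dimension of its label. A tetrahedron contributes an entry of the associator or its inverse, divided by the square roots of the dimensions on its edges $02$ and $13$.

Fix the set of edges labelled $\rho$, and call the others *group edges*. No face has exactly one edge $\rho$. A face with three edges $\rho$ contributes a summation over $G_n$. A face with three group edges contributes a Kronecker delta, the cocycle condition. The other faces have multiplicity one.

The associators are listed in [GRW, §5.1 and Proposition 5.1]. Each tetrahedron weight is the factor in the table below, multiplied by a power of $\mu^n$ and by Gaussians and values of $F_n$ at integral linear forms in the labels. Here $\delta$ is the Kronecker delta of such a form. The forms do not depend on $n$.

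| Group edges | Factor | Faces $\rho\rho\rho$ | Group faces |
|---|---|---|---|
| none | $\Delta^{-1}N_n^{-1/2}\delta$ | 4 | 0 |
| one | $\Delta^{-1}\delta$ or $\Delta^{-1}N_n^{-1/2}$ | 2 | 0 |
| two opposite | $\Delta^{-1}$ | 0 | 0 |
| a triangle | $\Delta^{-1/2}$ | 0 | 1 |
| all six | $1$ | 0 | 4 |

We count powers of $\sqrt{N_n}$ relative to the normalization of state sums. Give degree $1$ to $\sqrt{N_n}$, to $\Delta$, and to each summation over $G_n$. Give degree $-1$ to $\delta(k)=N_n^{-1}\sum_v\langle k;v\rangle_n$. Every edge then has degree $1$. A tetrahedron together with half of each of its faces has degree $-1$, except in the last row, where it has degree $-2$.

Suppose that some edge is labelled $\rho$, and that $t_0$ tetrahedra are of the last type. Choose a spanning forest of the dual graph whose roots are the other tetrahedra. For each of the $t_0$ tetrahedra, the cocycle condition on the face towards its parent follows from the conditions on its other three faces. Working inward from the leaves, we may delete these $t_0$ deltas.

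The total degree is now $(t+1)-(t+t_0)+t_0=1$. In particular the exponent of $\Delta$ is an integer. So this set of labellings contributes
$$\pm\kappa^n(\varepsilon^{n/2}-\varepsilon^{-n/2})S_n,$$
where $\kappa\in\mu^{\mathbb Z}\varepsilon^{\mathbb Z/2}$ and $S_n$ is a state sum. By Theorem B, this has the form (2).

If no edge is labelled $\rho$, the contribution is $|\mathrm{Hom}(H_1(Y,\mathbb Z),G_n)|$. This is a product of factors $N_n=\varepsilon^n+\varepsilon^{-n}-2$ and of orders $|G_n[m]|$ of torsion subgroups. The number $|G_n[m]|$ counts the fixed points of $\varepsilon^n$ on $m^{-1}L/L$. It is therefore the trace of the $n$-th power of a fixed permutation matrix. So this contribution also has the form (2).

Summing over the finitely many sets of edges proves the theorem. ∎

## References

* [BP] R. Benedetti, C. Petronio, *Branched Standard Spines of 3-Manifolds*, Lecture Notes in Math. 1653, Springer, 1997.
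* [BW] J. Barrett, B. Westbury, Invariants of piecewise-linear 3-manifolds, *Trans. Amer. Math. Soc.* 348 (1996).
* [De] P. Deligne, La conjecture de Weil II, *Publ. Math. IHÉS* 52 (1980).
* [DMOS] P. Deligne, J. Milne, A. Ogus, K. Shih, *Hodge Cycles, Motives, and Shimura Varieties*, Lecture Notes in Math. 900, Springer, 1982.
* [GRW] S. Garoufalidis, D. Radchenko, C. Wheeler, Real quadratic fields and finite quantum dilogarithms II: traces of quantum modular cocycles, arXiv:2611.12257.
* [KW] R. Kiehl, R. Weissauer, *Weil Conjectures, Perverse Sheaves and ℓ-adic Fourier Transform*, Springer, 2001.
* [La] G. Laumon, Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil, *Publ. Math. IHÉS* 65 (1987).
* [Mo] P. Monsky, Formal cohomology III: fixed point theorems, *Ann. of Math.* 93 (1971).
* [Ru] D. Ruelle, Zeta-functions for expanding maps and Anosov flows, *Invent. Math.* 34 (1976).
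* [RW1] D. Radchenko, C. Wheeler, Real quadratic fields and finite quantum dilogarithms I, arXiv:2609.21892.
* [RW2] D. Radchenko, C. Wheeler, manuscript on the rank one Stark conjecture for real quadratic fields, 2026; cited through [GRW, §1.2].
* [Sa] C. Sabbah, Systèmes holonomes d'équations aux $q$-différences, in *D-modules and Microlocal Geometry*, de Gruyter, 1993.
* [TV] V. Turaev, A. Virelizier, *Monoidal Categories and Topological Field Theory*, Birkhäuser, 2017.
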